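\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

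\title{Equivalences between GIT quotients of Landau--Ginzburg B-models on smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a reductive group, possibly disconnected, act on a smooth variety with a good quotient, subject to the Calabi--Yau condition. We prove that all generic GIT quotients have quasi-equivalent categories of B-branes, for every invariant superpotential. Generic means that a maximal torus has no strictly semistable points. In particular every generic crepant wall crossing gives a derived equivalence, whatever the stabilizers on the wall. The equivalences form a representation of the fundamental groupoid of a K\"ahler moduli space.
\end{abstract}

\tableofcontents

\section{Introduction}

Segal \cite{Seg} proved that if $\C^*$ acts on a vector space with trivial determinant, then the two GIT quotients have quasi-equivalent categories of B-branes for any invariant superpotential. He found one equivalence for each integer, and he conjectured that birational Calabi--Yau Landau--Ginzburg B-models always have equivalent brane categories.

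The physical explanation is due to Witten \cite{Wit}. The quotients are limits of one family of theories, and B-branes can be carried along any path in the parameter space that avoids the singular theories. For $\C^*$ this space is a punctured cylinder, and the transport is computed by the grade restriction rule of Herbst, Hori and Page \cite{HHP}. The explanation does not ask for the group to be $\C^*$, or for the target to be linear.

The mathematics has been extended in two directions. Halpern-Leistner \cite{HL} and Ballard, Favero and Katzarkov \cite{BFK} allow any smooth target, but they obtain equivalences only for balanced wall crossings, which are governed by one-parameter subgroups. This is enough for tori (see also \cite{Kaw}). Halpern-Leistner and Sam \cite{HLS}, building on \cite{DS,SVdB}, allow stabilizers of any rank and obtain an action of a fundamental groupoid. Their target must be a quasi-symmetric representation: the weights on each line must sum to zero. See \cite{EHKR} for the difficulties that arise in individual non-abelian models without this symmetry, and \cite{BHH} for the conjectured groupoid action for tori.

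Here we assume neither linearity nor quasi-symmetry. Let $G$ be a complex reductive group, not necessarily connected, with maximal torus $T$. Let $G$ act with finite kernel on a smooth irreducible quasi-projective variety $Y$ which has a good quotient $Y\to Z$. The action is \emph{Calabi--Yau} if every one-parameter subgroup fixing a point $y$ acts trivially on $\det T_yY$. A character $\ell$ of $G$ defines a semistable locus relative to $Z$, and hence a quotient stack $X_\ell=[Y^{ss}(\ell)/G]$. We call $\ell$ \emph{generic} if $T$ acts with finite stabilizers on its own $\ell$-semistable locus. This is the genericity condition of \cite[Prop.~2.1(1)]{HLS}.

\begin{thm}\label{main}
Suppose the action is Calabi--Yau, and let $W$ be an invariant superpotential with an R-charge, as in Section \ref{LG}.
\begin{enumerate}
\item For any generic characters $\ell_\pm$ there is a quasi-equivalence
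\[Br(X_{\ell_+},W)\simeq Br(X_{\ell_-},W).\]
In particular $D^b(X_{\ell_+})\simeq D^b(X_{\ell_-})$.
\item Let $\Theta$ be a lattice of characters containing generic characters $\ell_1,\dots,\ell_k$. Let $\mathfrak D\subsetneq\Theta\otimes\C^*$ be the discriminant defined in Section \ref{toriceq}, and give its complement the base points $e^{-r\ell_a}$, $r\gg0$. There is a functor from the fundamental groupoid to the homotopy category of dg-categories which sends the $a$th base point to $Br(X_{\ell_a},W)$. For $\theta\in\Theta$, it sends the loop $s\mapsto e^{-r\ell_a+2\pi is\theta}$ to tensoring with $\theta$.
\end{enumerate}
\end{thm}

When $\C^*$ acts on a vector space, $\mathfrak D$ is one point and we have the punctured cylinder. When any torus acts on a vector space, $\mathfrak D$ is the discriminant of \cite{GKZ}. Equivariant line bundles can be used in place of characters, by passing to the associated torus bundle. Doing this over the semistable locus of a wall gives the following.

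\begin{cor}\label{wall}
Let $G$ act on a smooth variety which is projective over an affine variety. Let $L_0$ be an ample linearization and let $L_\pm=L_0+\eps L'_\pm$ with $0<\eps\ll1$. Suppose that the $L_\pm$-semistable points for $T$ have finite stabilizers in $T$, and that the action on the $L_0$-semistable locus is Calabi--Yau. Then the quotient stacks for $L_+$ and $L_-$ are derived equivalent.
\end{cor}

The stabilizers on the wall may be non-abelian, disconnected and of any rank. For a local example, let $GL_n$ act on $(\C^n)^{\oplus k(n-1)}\oplus(\C^n\otimes\det^{-1})^{\oplus k}$, with $\ell_\pm=\det^{\pm1}$. This is not quasi-symmetric when $n\geq3$. Allowing disconnected groups also makes the result equivariant for any finite group of symmetries of the GIT problem.

We should say what we do not prove. We do not obtain Segal's conjecture for arbitrary birational maps. We also cannot weaken genericity to the assumption that $X_{\ell_\pm}$ are Deligne--Mumford, because our proof passes through the quotients by $T$. For non-abelian groups $\mathfrak D$ may be larger than the physical discriminant, and we do not compute the monodromy around it.

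Section \ref{LG} sets up B-branes and reduces the problem to linear local models. Section \ref{torus} treats tori, and Section \ref{reductive} treats general groups and finishes the proof.

\subsection{A sketch of the proof}

Think of $G=GL_2$ acting on a vector space. We add $M$ fields in the adjoint representation. This costs nothing, since a mass term removes them again. Where one of the new fields has distinct eigenvalues, the gauge group is broken to the normalizer of $T$. So over an open part of the affine quotient we only need toric equivalences, but they must be invariant under the Weyl group. Crossing toric walls one at a time destroys this symmetry.

We therefore carry sheaves along an invariant path in the Hori--Vafa mirror \cite{HV}. This uses the coherent-constructible correspondence of Bondal and Fang--Liu--Treumann--Zaslow \cite{Bon,FLTZ}, whose relation to variation of GIT was studied in \cite{Zhou,HZ,BHH}. We prove the part of it that we need.

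It remains to extend the equivalence across the points where the group is unbroken. Beilinson's theorem says that a complex on $\mathbb P^{M-1}$ has a unique extension to $[\C^M/\C^*]$ with generators in a given window of $M$ degrees. We show that our toric equivalences move degrees by an amount which is \emph{independent of $M$}. For large $M$ everything then stays well inside the window, and the extension is again an equivalence. This resembles the Babylonian tower theorem \cite{BV}. The extensions are unique, so they glue when $Y$ is not linear.

\section{Landau--Ginzburg B-models and flop kernels}\label{LG}

We fix an action of a torus $\C^*_R$ on $Y$ commuting with $G$, such that $-1$ acts as a central element of $G$ of order at most two. The superpotential $W$ is a $G$-invariant function of R-charge 2. Following \cite{Seg}, a B-brane on $(X,W)$ is an R-equivariant vector bundle with an endomorphism of R-charge 1 whose square is $W$. We write $Br(X,W)$ for the pre-triangulated dg-category that they generate.

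We use three standard facts. If $W\ne0$ then $Br(X,W)$ is the graded singularity category of $W^{-1}(0)$ \cite{PV}. It depends only on a neighbourhood of the critical locus \cite{Orl}. It is unchanged when we pass to the total space of a bundle $\cE\oplus\cE^\vee$ and add the pairing to $W$; this is Kn\"orrer periodicity \cite{Shi,Hir}.

\subsection{Flop kernels}

Consider a Calabi--Yau action with two Deligne--Mumford quotients $X_\pm$. Assume that the open set $Z^s\subset Z$ over which all stabilizers are finite is dense. Both $X_\pm$ are proper over $Z$, and they agree over $Z^s$.

\begin{defn}
A \emph{flop kernel} is an invertible Fourier--Mukai kernel $K\in D^b(X_+\times X_-)$, set-theoretically supported on $X_+\times_ZX_-$, together with an isomorphism $K\cong\cO_\Delta$ over $Z^s$.
\end{defn}

Invertibility gives $\Ext^j(K,K)=HH^j(X_+)$. This vanishes for $j<0$ and is torsion-free over $Z$ for $j=0$. So an isomorphism between two flop kernels is unique if it exists, and we write it as an equality. By the gluing theorem \cite[3.2.4]{BBD}, flop kernels form a sheaf of sets on the \'etale site of $Z$. For the same reason, if a finite group acts on the stack preserving $X_\pm$ and $K$, then $K$ is equivariant and \emph{descends} to a flop kernel between the quotients.

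\begin{lem}\label{rigid}
Let $S$ be a smooth curve. A family of flop kernels parametrized by $S$, defined \'etale locally near a point of $Z\times S$, is constant near that point.
\end{lem}
\begin{proof}
Take $Z$ affine. We first check that $HH^1(X_+)$ is torsion-free. Let $I$ be the union of the dominant components of the inertia stack of $X_+$. It is finite \'etale over $X_+$. On the coarse space, the zeroth Hochschild sheaf is the direct image of $\cO_I$, and $H^1(I,\cO)=0$ by relative Kawamata--Viehweg vanishing. In an orbifold chart, the first Hochschild sheaf only involves group elements which act trivially or as reflections. The former contribute vector fields. A reflection contributes the invariants in the normal bundle of its mirror, and these are zero. So $HH^1(X_+)$ is torsion-free. Also $HH^0(X_+)=H^0(I,\cO)$ is normal and finite over $Z$.

Let $s$ be a local parameter on $S$. After composing with an inverse, we may assume that the family $K$ goes from $X_+$ to itself and that $K|_{s=0}=\cO_\Delta$. The modules $\cH^j=\Ext^j(\cO_{\Delta\times S},K)$ are coherent on $Z\times S$, and $\cH^1/s\cH^1$ embeds in $HH^1(X_+)$. The torsion of $\cH^1$ is supported away from $Z^s$, so it maps to zero under this embedding. It is therefore divisible by $s$, and it vanishes by Nakayama's lemma. Hence the identity of $\cO_\Delta$ lifts to a map $\cO_{\Delta\times S}\to K$, which is an isomorphism near our point.

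Over $Z^s\times S$ this isomorphism differs from the given one by a unit, which equals $1$ at $s=0$. The divisor of that unit on $\operatorname{Spec}HH^0\times S$ is pulled back from the first factor, so it is zero. Thus the given isomorphism extends.
\end{proof}

So a connected group acting on the situation preserves every flop kernel. If the group is a torus, such as $\C^*_R$, every flop kernel is canonically equivariant.

\begin{lem}\label{potential}
For $W\neq0$, a flop kernel induces a quasi-equivalence $Br(X_+,W)\simeq Br(X_-,W)$. This is compatible with composition.
\end{lem}
\begin{proof}
The function $W\otimes1-1\otimes W$ acts on $K$ by zero, since it does so over $Z^s$. As $K$ has no negative self-Exts, it is in a unique way the direct image of an R-equivariant kernel on $X_+\times_\C X_-$. By uniqueness this respects composition, so the relative kernel is invertible. Its restriction to the zero fibres gives an equivalence of quasi-coherent derived categories. This preserves perfect complexes. It also preserves bounded coherent complexes, because it commutes with direct image to $X_\pm$. Now pass to singularity categories.
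\end{proof}

\subsection{Adjoint fields and local models}\label{models}

Let $M$ be a large even number and put $Y_M=Y\times\g^M$.

\begin{lem}\label{DM}
If $\ell$ is generic, then $G$ has finite stabilizers on $Y_M^{ss}(\ell)$.
\end{lem}
\begin{proof}
Take $Y$ affine. If the claim fails, some semistable point $(y,\varphi)$ is fixed by a non-trivial one-parameter subgroup $\lambda$ of $T$. Let $L$ be its centralizer in $G^0$. The connected centre of $L$ fixes $\varphi$, so $y$ is semistable for that torus. Hence the convex cone spanned by the $T$-weights of $\C[\overline{Ly}]$ contains an element with the same restriction to that torus as $\ell$. Averaging over the Weyl group of $L$ shows that the cone contains $\ell$. So some point of $Ly$ is $T$-semistable. It is fixed by $\lambda$, which contradicts genericity.
\end{proof}

Suppose $(y,\varphi)$ has closed orbit and stabilizer $H$. We call the pair $(H,V=T_yY)$ a \emph{local model}. The normal space to the orbit is $V\oplus\g^{M-1}\oplus\h$. Let $N$ be the sum of its non-trivial irreducible summands, and let $N'$ be the sum of those of $V^\vee$. Then
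\[\hat N=N\oplus N'\]
is self-dual, and $\dim N'\leq\dim Y$. Since $GL_M$ moves any point into $Y\times\g^{\dim G}$, there are finitely many local models up to conjugacy, and the list is independent of $M$. By Luna's slice theorem \cite{Luna}, the quotients $[N^{ss}(\ell_\pm)/H]$ are Deligne--Mumford, and a non-zero closed orbit in $N$ gives a local model whose group is a proper subgroup of $H$.

Every non-trivial one-parameter subgroup $\lambda$ of $H$ has a negative weight on $V$. So $\dim N^{\lambda<0}>\dim\h^{\lambda<0}$ and $H\cdot N^{\lambda\geq0}\neq N$. It follows that $Z^s$ is dense, both for the local models and for $Y_M$.

A \emph{chart} at a closed orbit is an $H$-equivariant map to the ambient variety from a saturated \'etale neighbourhood of the origin in the normal space $N\times\C^k$, inducing the identity on normal spaces. By Luna's theorem it identifies \'etale neighbourhoods in the two stacks. So a flop kernel $K$ for $[N/H]$ determines, through $K\boxtimes\cO_\Delta$, a germ of a flop kernel at that orbit. Any two charts are joined by linear interpolation in equivariant \'etale coordinates. By Lemma \ref{rigid}, the germ is independent of the chart.

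\begin{defn}
A \emph{compatible system} is a conjugation-invariant choice of flop kernel for each local model, whose germ at every non-zero closed orbit of $N$ is the one determined by the local model of that orbit.
\end{defn}

Since flop kernels form a sheaf, a compatible system glues to a flop kernel for $Y_M$. In the same way, a compatible system for the proper subgroups of $H$ glues to a flop kernel over $N/\!/H\setminus0$. We will build compatible systems by induction on $H$.

\section{Quotients of a vector space by a torus}\label{torus}

In this section $T$ is any torus, with character lattice $L$. It acts with finite kernel on $\C^d$, and the coordinate $x_j$ has degree $\beta_j\in L$, where $\sum\beta_j=0$. Let $E$ be the kernel of $\beta:\R^d\to L_\R$ and let $n=\dim E$. Then $e=(1,\dots,1)$ lies in $E$. The coordinate functions $v_j\in E^\vee$ span a cone $\Gamma$ over the polytope $P=\{\xi\in\Gamma:\xi(e)=1\}$.

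For generic $\ell$, let $\Sigma$ be the set of subsets $I$ such that $\ell$ lies in the cone spanned by the $\beta_j$ with $j\notin I$. The cones spanned by $\{v_j\}_{j\in I}$ form a simplicial fan with support $\Gamma$. The quotient $X$ is covered by the charts $U_I=\{x_j\neq0\text{ for }j\notin I\}$ \cite[Ch.~14]{CLS}.

\subsection{The mirror}\label{mirror}

For $t\in L_\C$ put $\theta=\im t/2\pi$, and define
\[\check X_t=\Big\{z\in(\C^*)^d:\prod z_j^{\beta_j}=e^{-t}\text{ in }L\otimes\C^*\Big\},\qquad w=\sum z_j,\qquad\phi=\sum|z_j|.\]
Write $z_j=e^{y_j+2\pi im_j}$. The angles $m$ range over
\[\TT_t=\tilde\TT_t/\Z^d,\qquad\tilde\TT_t=\bigsqcup_{\chi\in L}E_\chi,\qquad E_\chi=\beta^{-1}(\chi-\theta).\]
This is a finite union of real $n$-tori. A splitting of $\beta$ identifies the $\TT_t$ for different $t$ by translations. The moment map $\xi=\sum|z_j|v_j$ identifies the closure of the set of absolute values with $\Gamma$ \cite[\S12.2]{CLS}. So $w$ gives a continuous homogeneous function $w_t(m,\xi)$ on $\TT_t\times\Gamma$. It involves only those $m_j$ for which $v_j$ lies in the smallest face containing $\xi$.

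We call $t$ \emph{singular} if the closure of $\check X_t$ in $\C^d$ contains a point $z\neq0$ with $\sum z_jv_j=0$, and \emph{regular} otherwise. The singular locus is Zariski closed in $L\otimes\C^*$. Explicitly, such a point has the form $z_j=\beta_j(\sigma)$, its support $J$ indexes a face of $\Gamma$, and
\[\prod_{j\in J}\beta_j(\sigma)^{\beta_j(\lambda)}=e^{-t(\lambda)}\]
for each cocharacter $\lambda$ killed by all $\beta_j$ with $j\notin J$. A pair of opposite weights only contributes a sign. This proves:
\begin{equation}\label{finite}
\parbox{0.85\linewidth}{The singular locus depends only on the set of weights, the parities of their multiplicities, and the differences between the multiplicities of opposite weights.}
\end{equation}

Now let $\re t=r\ell$ and $r\to\infty$. Since $r\ell=\sum\log(\phi/|z_j|)\beta_j$, every limit of points $z/\phi$ has support in $\Sigma$, so the corresponding $v_j$ are independent. This has three consequences.
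\begin{itemize}
\item There is a region $\mathcal U_\ell=\{\re t=r\ell,\ r\geq r_0\}$ of regular parameters.
\item On $P$, the function $w_t$ converges uniformly to $w_\Sigma(m,\xi)=\sum_{j\in I}b_je^{2\pi im_j}$, where $\xi=\sum_{j\in I}b_jv_j$ with $b_j\geq0$ and $I\in\Sigma$.
\item Let $c(t)$ be the least value of $|w|/\phi$ at a non-zero point of the closure of $\check X_t$ satisfying $\phi\sum z_jv_j=w\xi$, or $1$ if there is none. Then $c(t)\to1$.
\end{itemize}
The function $c$ is lower semicontinuous, and positive at all regular parameters. We call $t\in\mathcal U_\ell$ \emph{far} if $r$ exceeds a threshold beyond which $c(t)>\frac12$ and $|w_t-w_\Sigma|<\frac14$ on $P$.

\begin{lem}\label{isotopy}
Let $\gamma$ be a smooth path of regular parameters, and let $\Xi\subset\TT_{\gamma(0)}\times P$ be a compact set on which $\im w_{\gamma(0)}>0$. There is a contact isotopy $g_s$ of the cosphere bundle such that $\im w_{\gamma(s)}>0$ on $g_s(\Xi)\cap(\TT_{\gamma(s)}\times P)$. Given finitely many $s>0$ at which $\gamma(s)$ is far, we can arrange that $\im w_\Sigma>0$ there too.
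\end{lem}
\begin{proof}
The function $w_t$ need not be smooth along $\partial\Gamma$, so we enlarge the cone. Put $b_j=|z_j|/\phi$, $p_0=\sum b_jv_j$ and $p_*=\frac1d\sum v_j$. For small $\eps>0$ the function
\[\psi=\phi\prod b_j^{-\eps/d}\]
is strictly convex in $y$, and $d\psi=\psi p$ with $p=p_0+\eps(p_0-p_*)$. The map $(m,d\psi)$ identifies $\check X_t$ with a conic neighbourhood of $\TT_t\times(\Gamma\setminus0)$. The symplectic form becomes a multiple of the K\"ahler form with potential $\psi$. The function $\rho=\im w/\psi$ has compact positive superlevel sets in the cosphere bundle.

The gradient flow of $\im w$ is the Hamiltonian flow of a multiple of $\re w$, so it is a contact flow. We have $\nabla\psi=e$, $|e|^2=\psi$ and $dw(e)=w$. By Cauchy--Schwarz,
\[\psi\dot\rho=|dw|^2-(\im w)^2/\psi\geq0,\]
with equality only if $\re w=0$ and $\sum z_jv_j=wp$. Call such a point \emph{stationary} if also $\rho>0$.

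Fix $\kappa>0$. We claim that $\psi/\phi\to1$ as $\eps\to0$, uniformly on the set where
\begin{equation}\label{inside}p_0+\kappa\eps(p_0-p_*)\in P.\end{equation}
Indeed the Legendre transform $u$ of $\log\phi$ is convex and uniformly continuous on $P$, and
\[0\leq\log(\psi/\phi)=\eps\,du_{p_0}(p_0-p_*)+O(\eps)\leq\frac{u(p_0+\kappa\eps(p_0-p_*))-u(p_0)}{\kappa}+O(\eps).\]

The claim applies on $\Xi$, so $\rho\to\im w_{\gamma(0)}$ there. Next take a sequence of stationary points with $\eps\to0$ and parameters tending to $\gamma(s)$. Then $\liminf|w|/\phi\geq c(\gamma(s))$, so eventually $|w|\geq\kappa_0\phi$ for some $\kappa_0>0$. For $f\in\Gamma^\vee$ we get $\kappa_0|p(f)|\leq p_0(f)$. Hence $p_0+\kappa_0p\in\Gamma$, which is \eqref{inside} with $\kappa=\kappa_0/(1+\kappa_0)$. We conclude that $\liminf\rho\geq c(\gamma(s))$.

Choose a smooth function $c'$ with $0<c'(s)<c(\gamma(s))$ and $c'(0)<\min_\Xi\im w_{\gamma(0)}$, equal to $\frac12$ at the prescribed times. For small $\eps$, the compact set $\{\rho=c'(s)\}$ contains no stationary point. So if we run the flow fast enough as $s$ increases, the condition $\rho\geq c'(s)$ is preserved. Cut the Hamiltonian off away from this region. Where $\rho\geq c'(s)$ and $p\in P$, we have $\im w_{\gamma(s)}(m,p)\geq c'(s)-o(1)$, which proves both assertions.
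\end{proof}

\subsection{A-branes}

We use the microsupport $SS$ of \cite{KS}. A bounded complex of sheaves $B$ on $\TT_t$ is a \emph{positive brane} if $\im w_t(m,\xi)>0$ whenever $(m,\xi)\in SS(B)$ and $\xi\in\Gamma\setminus0$. A complex $A$ is a \emph{negative brane} if $\im w_t(m,\xi)<0$ whenever $(m,-\xi)\in SS(A)$ and $\xi\in\Gamma\setminus0$. Other covectors are unconstrained. Using $w_\Sigma$ instead, we get \emph{$\Sigma$-positive} and \emph{$\Sigma$-negative} branes.

Call a one-parameter family of sheaves \emph{Lipschitz} if on its microsupport the covector along the parameter is bounded by a constant times the fibre covector. A brane \emph{along} a path is a Lipschitz family whose fibre covectors satisfy the inequality above. By \cite{GKS}, a contact isotopy moves any sheaf in a Lipschitz family, and the microsupport follows the isotopy. So Lemma \ref{isotopy} produces positive branes along paths. Replacing $w$ by $-w$ produces negative ones.

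We will repeatedly use the following consequence of \cite[\S5.4]{KS} and Tamarkin's estimate for non-proper direct images \cite[Thm.~1.16]{GS}.
\begin{equation}\label{NC}
\parbox{0.85\linewidth}{Take two Lipschitz families on the product of a compact manifold and a vector space. If $|\xi|+|\xi'|\leq\text{const}\cdot|\xi+\xi'|$ for their fibre covectors $\xi,\xi'$ at each point, then $R\Gamma_c$ of their tensor product is constant.}
\end{equation}
Define two pairings,
\begin{align*}
\langle B,A\rangle&=R\Gamma(\TT_t,B\otimes A)[n],\\
(B,A)&=R\Gamma_c\big(\{(m,m-u):m\in\TT_t,\ u\in\operatorname{int}\Gamma^\vee\},\,B\boxtimes A\big)[2n].
\end{align*}
The second is integrated over an open subset of $\TT_t\times E$.

Let $\cP$ and $\cQ$ be the direct images with proper support of the constant sheaves on the open subsets $\{m_j<\frac14\ \forall j\}$ and $\{m_j>-\frac14\ \forall j\}$ of $\tilde\TT_t$. Give the component $E_\chi$ degree $-\chi$ in $\cP$ and degree $\chi$ in $\cQ$. Unit translations make both into sheaves of graded $\C[x_1,\dots,x_d]$-modules, with free stalks of rank one. Restricting to $U_I$ drops the inequalities with $j\notin I$.

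For sheaves of modules we impose the brane conditions on each chart $U_I$. In this sense $\cP$ is $\Sigma$-positive and $\cQ$ is $\Sigma$-negative, and both are branes along any path of far parameters. Pairing with $\cP$ or $\cQ$ turns a sheaf on $\TT_t$ into a quasi-coherent complex on $X$. If both arguments of a pairing come from $\tilde\TT_t$, the pairing has a $\Z^d$-grading, and all the isomorphisms below preserve it.

\begin{lem}\label{pairing}
\begin{enumerate}
\item If $B$ is positive and $A$ is negative along a path, then $(B,A)$ is constant.
\item $\langle\cP,\cQ\rangle=\cO_\Delta$ on $X\times X$.
\item If $B$ is $\Sigma$-positive and $A$ is $\Sigma$-negative, there is a natural isomorphism
\[R\Gamma\big(X,\langle B,\cQ\rangle\otimes\langle\cP,A\rangle\big)\cong(B,A).\]
\end{enumerate}
\end{lem}
Part 2 is a form of the resolution of the diagonal in \cite{HHL}.
\begin{proof}
1. The outward conormals of the domain of integration at $(m,m')$ are the $(-\xi,\xi)$ with $\xi\in\Gamma$ and $\xi(m-m')=0$. They satisfy the closed condition $w_t(m,\xi)=w_t(m',\xi)$. So by compactness they stay uniformly away from the negatives of the covectors of $B\boxtimes A$, and \eqref{NC} applies.

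2. On $U_I\times U_J$, the piece of multidegree $k\in\Z^d$ and second degree $\chi$ is $R\Gamma_c[n]$ of the open convex subset of $E_\chi$ where $m_j<k_j+\frac14$ for $j\in I$ and $m_j>-\frac14$ for $j\in J$. Since $\Sigma$ is a fan, some vector of $E$ vanishes on $I\cap J$, is negative on $I\setminus J$ and is positive on $J\setminus I$. So the set is non-empty exactly when $k_j\geq0$ for all $j\in I\cap J$. These are the monomials of $\cO_\Delta$.

3. The space $\Gamma(U_I,\cQ_m\otimes\cP_{m'})$ has a basis indexed by lifts $(m,m')$, up to simultaneous translation, such that $m-m'\in E$ and $(m_j,m'_j)\in R_0$ for all $j\in I$. Here
\[R_0=\bigcup_{k\in\Z}\{(a,a'):a>k-\tfrac14,\ a'<k+\tfrac14\}.\]
For $0\leq\kappa\leq1$, let $R_\kappa$ be the open region under the $(1,1)$-periodic zigzag made of the segments
\[(-\tfrac14+\kappa u,-\tfrac14+u)\quad\text{and}\quad(\tfrac14+u,\tfrac14+\kappa u),\qquad|u|\leq\tfrac1{2+2\kappa}.\]
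Thus $R_1=\{a>a'\}$. Let $\Omega_I^\kappa\subset\TT_t\times E$ be the set where $(m_j,m'_j)\in R_\kappa$ for all $j\in I$. Our left-hand side is the \v Cech complex formed from the $R\Gamma_c(\Omega^0_I,B\boxtimes A)[2n]$.

An outward conormal $(-\alpha,\alpha')$ of $R_\kappa$ at $(a,a')$ has $\alpha,\alpha'\geq0$. It satisfies $\alpha\sin2\pi a\leq\alpha'\sin2\pi a'$, because $\cos2\pi\kappa u\geq\kappa\cos2\pi u$. So the outward conormals $(-\xi,\xi')$ of $\Omega_I^\kappa$ have $\xi,\xi'\in\Gamma$ and $\im w_\Sigma(m,\xi)\leq\im w_\Sigma(m',\xi')$. By \eqref{NC} we may replace $\kappa=0$ by $\kappa=1$.

The stalk at $u=m-m'$ of the \v Cech complex of the sheaves $\C_{\Omega^1_I}$ computes $H^*(P,P_u)$, where $P_u$ is the full subcomplex of $\Sigma$ on the vertices with $u_j\leq0$. This subcomplex is a deformation retract of the convex set $\{\xi\in P:\xi(u)\leq0\}$. So the stalk is $\C$ when $u\in\operatorname{int}\Gamma^\vee$ and is zero otherwise.
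\end{proof}

\subsection{Quasi-equivalences}\label{toriceq}

Let $\gamma$ be a path of regular parameters from a far point of $\mathcal U_{\ell_+}$ to a far point of $\mathcal U_{\ell_-}$. From now on, branes along $\gamma$ must also satisfy the $\Sigma_\pm$-conditions at the two ends. By Lemma \ref{isotopy} there are positive and negative branes $B,A$ which start at $\cP,\cQ$ over $X_+$. Likewise there are $B',A'$ which end at $\cP,\cQ$ over $X_-$. Lemma \ref{pairing} gives
\[K_\gamma:=\langle B_1,\cQ\rangle=(B,A')=\langle\cP,A'_0\rangle,\]
so $K_\gamma$ is independent of the choices. Write $\Phi_\gamma$ for its functor.

\begin{prop}\label{toric}
$K_\gamma$ is a flop kernel, with the following properties.
\begin{enumerate}
\item $\Phi_\gamma\langle B''_0,\cQ\rangle\cong\langle B''_1,\cQ\rangle$ for every positive brane $B''$ along $\gamma$.
\item It depends only on the homotopy class of $\gamma$ as a path from $\mathcal U_{\ell_+}$ to $\mathcal U_{\ell_-}$, and it respects composition. Translating $\gamma$ by $2\pi i\chi$, for $\chi\in L$, replaces $\Phi_\gamma$ by $\chi\otimes\Phi_\gamma(\chi^{-1}\otimes-)$.
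\item Let $J$ index a face of $\Gamma$, let $T'$ be the identity component of $\bigcap_{j\notin J}\ker\beta_j$, and let $K'$ be the kernel for $T'$ acting on $\C^J$. Let $D\subset(\C^*)^{J^c}$ be a subtorus complementary to the image of $T$. Then $K_\gamma$ restricts to the descent of $K'\boxtimes\cO_\Delta$ along
\[[\C^J\times D/T']\to[\C^J\times(\C^*)^{J^c}/T].\]
\end{enumerate}
\end{prop}
\begin{proof}
The kernel of the reversed path is $\langle B'_0,\cQ\rangle=\langle\cP,A_1\rangle$. By Lemma \ref{pairing}, its two composites with $K_\gamma$ are $(B,A)$ and $(B',A')$. Each equals $(\cP,\cQ)=\cO_\Delta$. So $K_\gamma$ is invertible. It is coherent because $\Phi_\gamma$ preserves perfect complexes and $\cO_\Delta$ is generated by exterior products of these.

The preimage of $Z^s$ is covered by the charts $U_I$ for which $I$ indexes a face of $\Gamma$ and the $v_j$, $j\in I$, are independent. On such a chart $\cP$ itself is a brane along $\gamma$, and this identifies $K_\gamma$ with $\cO_\Delta$. For an invariant function $f$, the endomorphism $f\otimes1-1\otimes f$ of $K_\gamma$ is therefore torsion, hence zero. So $K_\gamma$ is a flop kernel.

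Part 1 holds because both sides equal $(B'',A')$. It implies compatibility with composition, if we choose the brane along the composite path to be $\Sigma$-positive at the junction. A brane along $\gamma$ is a brane along all nearby paths with the same ends, and paths of far parameters give $\cO_\Delta$. This proves homotopy invariance. Translation by $2\pi i\chi$ only relabels the components $E_\chi$.

For part 3, invert $x_j$ for $j\notin J$. Then $\cP$ comes from a sheaf pulled back along $m\mapsto(m_j)_{j\in J}$, and on this face $w_t$ is the corresponding function for $T'$. So we may take $B$ to be pulled back from a brane for $T'$. The fibres of the projection meet each set $\{m_j>\text{const},\ j\notin J\}$ in a non-empty open convex set. Integrating along them identifies the piece of $K_\gamma$ of multidegree $k$ and second degree $\chi$ with the piece of $K'$ of degrees $(k_j)_{j\in J}$ and $\chi|_{T'}$, compatibly with multiplication. This is the stated descent.

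All these isomorphisms respect the identifications with $\cO_\Delta$. This can be checked on the open torus, where $\cP$ is a local system and the families starting from it are constant.
\end{proof}

By Lemma \ref{rigid}, $K_\gamma$ is independent of the basis of weight vectors. Adding a $T$-invariant coordinate replaces $K_\gamma$ by $K_\gamma\boxtimes\cO_\Delta$. Part 3 shows this where the coordinate is non-zero, and both kernels are invariant under translation.

Now return to Theorem \ref{main}. Call a local model \emph{toric} if $H^0$ is a torus. The \emph{discriminant} $\mathfrak D$ consists of the $e^{-t}\in\Theta\otimes\C^*$ such that $t$ is singular for the action of $H^0$ on $N$, in some toric local model. It is closed, and by \eqref{finite} it is independent of the even number $M$. It misses the regions $\mathcal U_\ell$ for generic $\ell$, with $r_0$ independent of $M$. So any two of these regions are joined by a path $\gamma$ in $\Theta_\C$ avoiding $\mathfrak D$.

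Fix such a path. For each $M$ we prolong it inside $\mathcal U_{\ell_\pm}$ until its ends are far. For a toric model, the kernel $K_\gamma$ for $H^0$ is invariant under $H/H^0$, because $\gamma$ is. So it descends to $[N/H]$. By Proposition \ref{toric}(3) and transitivity of descent, these kernels form a compatible system on the toric models.

\section{Quotients by a reductive group}\label{reductive}

\subsection{Grade restriction}

Fix a local model. Let $X$ be either of $X_\pm=[N^{ss}(\ell_\pm)/H]$, and let $i:X\to\hat X=[\hat N^{ss}(\ell_\pm)/H]$ be the inclusion. The stack $\hat X$ may have infinite stabilizers. Scaling $N'$ gives an \emph{auxiliary grading}, for which $\cE$ is the degree zero part of $i^*i_*\cE$.

A \emph{flavour torus} is a torus $F$ acting on $N$ and $N'$, commuting with $H$, such that $\hat N$ is self-dual for $H\times F$. For a real cocharacter $\nu=(\lambda,\eta)$ of $H\times F$ put
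\[h(\nu)=\tfrac14\sum_{\beta}|\beta(\nu)|-\tfrac14\sum_\alpha|\alpha(\nu)|,\]
where $\beta$ runs over the degrees of the coordinates on $N$ and $\alpha$ over the roots of $H$. Define $\hat h$ in the same way from $\hat N$. It is the support function of a zonotope $\hat\nabla$.

In this section a \emph{constant} $C$ may depend on $Y$, on the paths, and on a bound for the weights of the flavour torus, but \emph{not on $M$}. If $\nu$ fixes a point of $X$, then $|\lambda|\leq C|\eta|$, because $X$ is Deligne--Mumford. So there $0\leq\hat h(\nu)-h(\nu)\leq C|\eta|$. By the \emph{degrees} of a complex at $(x,\nu)$, where $\nu$ is rational and fixes $x$, we mean the $\nu$-degrees in its derived fibre at $x$.

\begin{defn}
For $F=\C^*$, let $D^{\geq a}$ consist of the equivariant objects of $D^b(X)$ whose degrees at every $(x,\nu)$ with $\nu=(\lambda,1)$ are at least $a-h(\nu)$. A flop kernel, given for all large $M$, is \emph{controlled} if its functor and its inverse send $D^{\geq a}$ into $D^{\geq a-C}$, for every flavour $\C^*$ and every $a$.
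\end{defn}

Control is preserved by composition and by conjugation with a fixed character.

Fix a real character $\delta_0$ of $G$ such that $\delta_0(\lambda)$ is irrational for every rational $\lambda$ with $\ell_+(\lambda)\neq0$ or $\ell_-(\lambda)\neq0$. We extend it to real characters $\delta$ of $H\times F$, chosen generically so that $\delta(\nu)$ is also irrational for rational $\nu$ with $\eta\neq0$. A complex is \emph{$\delta$-restricted} if its degrees satisfy
\[|\deg-\delta(\nu)|<\hat h(\nu)\qquad\text{whenever }\eta\neq0.\]
Let $\cT_\delta$ be the bundle associated to the sum of the irreducible representations of $H\times F$ with all weights in $\delta+\hat\nabla$. It is $\delta$-restricted.

\begin{lem}\label{teleman}
Let $H_1\subset H_2\subset H\times F$, where $H_2$ contains $H$, and $H_1$ is trivial or contains $H$. For a character $\zeta$, let $S_2\subset S_1\subset\hat N$ be the two semistable loci. Let $\cE,\cE'\in D^b[S_1/H_2]$. Suppose that
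\[\deg\cE'-\deg\cE<2\hat h(\nu)\]
at every $(x,\nu)$ with $\zeta(\nu)>0$ and $\nu$ not in $H_1$. Then restriction to $S_2$ is an isomorphism on $\RHom(\cE,\cE')$. The same holds on invariant principal open sets, and for $N$ and $h$ if $H_2^0$ acts with trivial determinant.
\end{lem}
\begin{proof}
The quantization theorem \cite{Tel}, \cite[Thm.~3.29]{HL} says that this inequality allows us to remove the Kempf--Ness stratum of $\nu$. Choose the norm to be very large in the directions transverse to $H_1$. Then the points of $S_1$ have arbitrarily small instability, while that of the other points is bounded below. So $S_1\setminus S_2$ is the union of the least unstable strata, and their cocharacters are not in $H_1$.
\end{proof}

In particular, when $H\subset H_1$, an isomorphism on $S_2$ between $\delta$-restricted complexes extends uniquely to $S_1$. The next lemma adapts the argument of \v Spenko and Van den Bergh \cite{SVdB}, as used in \cite{HLS}.

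\begin{lem}\label{window}
The algebra $\End\cT_\delta$, taken on $[\hat N/H\times F]$, has finite global dimension. Let $\cE$ be a complex on the $\zeta$-semistable locus which is supported on stable points. Then on the semistable locus
\[\cT_\delta\otimes^L_{\End\cT_\delta}\RHom(\cT_\delta,\cE)\cong\cE.\]
\end{lem}
\begin{proof}
We treat connected $H$; in general one induces the complexes below from $H^0$. Let $\Pi=\delta+\sum[-\frac14,\frac14]\beta$, summed over the coordinates of $\hat N$, and let $\rho_H$ be half the sum of the positive roots. For dominant $\chi$ write $\chi+\rho_H=\chi_0+\nu$, where $\chi_0$ is the closest point of $\Pi$ in an invariant metric. The bundle $V_\chi$ is a summand of $\cT_\delta$ exactly when $\nu=0$. List the vectors $\nu$ that occur in order of non-decreasing length.

For $\nu\neq0$, twist the structure sheaf of the subspace $\{x_\beta=0:\beta(\nu)<0\}$ by $\chi$, and take its derived induction from the Borel subgroup. Call the result $C_\chi$. Its Koszul resolution has weights $\chi+\sum\beta$, summed over subsets of those coordinates. By self-duality $\chi_0+\sum\beta$ lies in $\Pi$, and for a non-empty subset it lies off the face normal to $\nu$. So Bott's theorem gives a map $V_\chi\to C_\chi$ whose cone is built from bundles with shorter $\nu$.

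The functions on the subspace have non-negative $\nu$-degree. So, again by Bott's theorem, $C_\chi$ is right orthogonal to all bundles earlier in the list. It vanishes on the semistable locus if $\zeta(\nu)<0$, and on the stable locus if $\zeta(\nu)\leq0$. Applying this to $V_\chi^\vee$ and dualizing gives a map $C'_\chi\to V_\chi$, with cone built from earlier bundles. The complex $C'_\chi$ is left orthogonal to the earlier bundles, and it vanishes on the stable locus if $\zeta(\nu)\geq0$.

Let $\pi_\nu$ be the right adjoint projection onto the cocomplete subcategory generated by the bundles up to $\nu$ in the list. By induction $\pi_0$ preserves perfect complexes. Applying it to sheaves at the origin shows that the graded simple modules of $\End\cT_\delta$ are perfect. This proves the first claim.

Now let $j$ be the inclusion of the semistable locus, so that $j_*\cE$ is the colimit of the $\pi_\nu j_*\cE$. Consider the cone on the map to $\pi_\nu j_*\cE$ from its predecessor. It is generated by the $C_\chi$ with this $\nu$, so it vanishes on the semistable locus if $\zeta(\nu)<0$. If $\zeta(\nu)\geq0$, it is right orthogonal to the $C'_\chi$ and to the earlier bundles, so it is zero. Hence $j^*\pi_0j_*\cE\cong\cE$.
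\end{proof}

For trivial $F$ write $\cT=\cT_{\delta_0}$. Let $\Lambda$ and $\hat\Lambda$ be its endomorphism algebras on $[N/H]$ and $[\hat N/H]$. For $F=\C^*$, say that an irreducible representation has \emph{level} $a$ if its weights lie in $(\delta_0,a)+\hat\nabla$. It is then a summand of $\cT$ equipped with a grading.

\begin{cor}\label{generate}
On $X\times X$ we have $\cT\otimes^L_\Lambda\cT^\vee\cong\cO_\Delta$. If $\cE\in D^{\geq a}$, then the $\Lambda$-module $\RHom_X(\cT,\cE)$ lies in the thick subcategory generated by the projectives of levels at least $a-C$. So $\cE$ is generated by the bundles of those levels.
\end{cor}
\begin{proof}
The algebra $\hat\Lambda$ is non-negatively graded for the auxiliary grading, with degree zero part $\Lambda$. For the first claim apply Lemma \ref{window} to $i_*\cE$, restrict to $X$, and take auxiliary degree zero.

For the second, add $k$ pairs of coordinates of degrees $(0,\pm1)$. This lengthens $\hat\nabla$ by $k$ in the flavour direction. For large $k$ the pull-back of $i_*\cE$ is $\delta$-restricted, with $\delta=(\delta_0,a-C+k/2)$. Extend $\ell_\pm$ to a general character of $H\times\C^*$, so that the semistable points in the support are stable. Lemmas \ref{window} and \ref{teleman} then show that the pull-back is generated by $\cT_\delta$ on all of $\hat X\times\C^{2k}$. Restrict back to $\hat X$. By Lemma \ref{teleman}, $\RHom_{\hat X}(\cT,\cT)=\hat\Lambda$. So $\RHom(\cT,i_*\cE)$ is generated by the stated projectives over $\hat\Lambda$. Finally, a $\Lambda$-module is a summand of its derived tensor product with $\Lambda$ over $\hat\Lambda$.
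\end{proof}

\subsection{A uniform bound for tori}

\begin{prop}\label{bound}
For a toric local model, $K_\gamma$ is controlled.
\end{prop}
\begin{proof}
We may replace $H$ by $T=H^0$ and use the notation of Section \ref{torus}. Let $\eta_j$ be the flavour degree of $x_j$. After adding a bounded number of $T$-invariant coordinates, we may assume $\sum\eta_j=0$ and $\eta|_E\neq0$. The inverse kernel belongs to the reversed path, so it suffices to treat $\Phi=\Phi_\gamma$.

\emph{Step 1: reduction to a vanishing statement.} Choose integral generators $f$ of the rays of $\Gamma^\vee$. Let $\mathcal K$ be the Koszul complex on the invariants $x^f$, graded so that its lowest flavour degree is zero. We will show that for line bundles $\cL,\cL'$ of levels $a,a'$,
\begin{equation}\label{vanish}
R\Gamma\big(X_-,\Phi(\cL\otimes\mathcal K)\otimes\cL'\big)\text{ vanishes in flavour degrees below }a+a'-C.
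\end{equation}
Granting this, Corollary \ref{generate} lets us replace $\cL'$ by any object of $D^{\geq a'}$. Take the structure sheaf of a fixed point $x$ over the origin, twisted by a character of $\nu$-degree $b$. It lies in $D^{\geq b-h(\nu)}$, and $\mathcal K|_x$ has zero differential. So the degrees of $\Phi\cL$ at $x$ are at least $a-h(\nu)-C$. Every fixed point specializes under scaling to one over the origin, so $\Phi\cL\in D^{\geq a-C}$. Another use of Corollary \ref{generate} gives the proposition.

\emph{Step 2: branes for $\cL$ and $\cL'$.} By the definition of level, the generator of $\cL$ has degree
\[(\chi,b)=\sum\mu_j(\beta_j,\eta_j)+(\theta,a+O(1)),\qquad|\mu_j|<\tfrac14,\quad\theta=O(1),\]
and similarly for $\cL'$. Move the ends of $\gamma$ so that their imaginary parts are $2\pi\theta$ and $-2\pi\theta'$. We can arrange that $\gamma$ has a middle part of bounded length, lying in a fixed compact set of regular parameters, and that only $r$ varies on its two outer parts.

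Put $m=\mu+e/4\in E_\chi$ and $m'=-\mu'-e/4\in E_{-\chi'}$. The skyscraper sheaves satisfy $\langle\C_m,\cQ\rangle=\cL$ and $\langle\cP,\C_{m'}\rangle=\cL'$. The first is a positive brane on the initial part of $\gamma$, and the second is a negative brane on the final part.

Convolving with the constant sheaf on the half-open segment $[-f,0)$ replaces $\langle B,\cQ\rangle$ by the fibre of multiplication by $x^f$. Let $B_0$ be the convolution of $\C_m$ with all these segments, using $[0,f)$ instead when $\eta\cdot f<0$. Up to a shift, $\langle B_0,\cQ\rangle=\cL\otimes\mathcal K$. The support of $B_0$ is compact, and $\eta\leq\eta\cdot m$ on it. A point of $SS(B_0)$ has the form $(m+\sum u_ff,\xi)$ with $\xi\in\Gamma$, where $u_f\in\Z$ unless $\xi(f)=0$. So $B_0$ is also positive on the initial part. After a small linear deformation we may assume that its non-zero covectors lie in $\operatorname{int}\Gamma$.

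Suppose we continue $B_0$ as a positive brane along the middle part, with covectors in $\operatorname{int}\Gamma$, ending at $B_1$. Lemma \ref{isotopy} continues it to the end of $\gamma$. By Proposition \ref{toric}(1) and Lemma \ref{pairing}, the complex in \eqref{vanish} is a shift of $(B_1,\C_{m'})$. This is the sum of the pieces
\[R\Gamma_c(m''+\operatorname{int}\Gamma^\vee,B_1),\qquad m''\in(m'+\Z^d)\cap E_\chi,\]
and the piece at $m''$ has flavour degree $a+a'-\eta\cdot(m''-m)+O(1)$. We must make it vanish when $\eta\cdot m''>\eta\cdot m+C$.

\emph{Step 3: good levels.} Regard the $(\beta_j,\eta_j)$ as weights of $T\times\C^*$. For regular $t$, call $c\in\R$ \emph{good} if $(t,t')$ is regular for this larger torus whenever $\im t'=-2\pi c$. The condition is $\Z$-periodic in $c$.

Consider points $z\in\check X_t$ with $\phi=1$, for $t$ in a compact set of regular parameters. Suppose they converge to a point with $z_j=\beta_j(\sigma)+\sigma'\eta_j$. Regularity forces $\sigma'\neq0$. So $\eta_j=-\beta_j(\re(\sigma/\sigma'))$ off the support of the limit, and therefore
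\begin{equation}\label{proper}\textstyle\sum\eta_j\log|z_j|\text{ stays bounded.}\end{equation}
This shows that the singular locus for $T\times\C^*$ is proper over the regular locus for $T$. Being algebraic, it has finite fibres. So every regular $t$ has a good level, which stays good nearby.

By \eqref{finite}, only finitely many singular loci occur as $M$ and the flavour action vary with bounded weights. This is the source of the uniformity. Hence we can divide the middle of $\gamma$ into a bounded number of intervals, each with a good level. By periodicity we obtain an increasing step function $c(s)$ of good levels with
\[\eta\cdot m+1<c(s)<\eta\cdot m+C.\]

\emph{Step 4: the flow.} The auxiliary choices in this step may depend on $M$. Following Tamarkin (see \cite{GS}), add a real variable $m_0$ with dual variable $\tau$. On the part of $T^*(E_\chi\times\R)$ where $\xi\in\operatorname{int}\Gamma$, consider the homogeneous functions
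\[\hat w=w-\frac\tau{2\pi}\sum\eta_j\log z_j,\qquad\cH=\im\hat w+c(s)\tau.\]
The Hamiltonian flow of a multiple of $\re\hat w$ fixes $\tau$, and it moves $z$ by the gradient of $\cH$ in the K\"ahler metric with potential $\phi$. Along it $\dot\xi=\sum\im(z_j)v_j$, so $|\dot\xi(f)|\leq\xi(f)$ for $f\in\Gamma^\vee$. Thus the flow is complete.

On $\{\cH=0,\ \tau\geq0\}$ the ratio $|\sum z_jv_j-\tau\eta/2\pi|/(\phi+\tau)$ is bounded away from zero. Indeed, suppose it tends to zero along a sequence. Then $\tau$ and $\phi$ are comparable, because $t$ is regular and $\eta|_E\neq0$. Evaluating on $e$ gives $w/\phi\to0$, so $\sum\eta_jm_j\to c(s)$. With \eqref{proper}, this contradicts the goodness of $c(s)$. So on this set the flow increases $\cH$ at a rate which is at least a fixed multiple of $\phi+\tau$.

On the other hand $\partial_s\cH=O(\phi+\tau)$ at fixed $\xi$. For this, note that $\dot y$ minimizes $\sum|z_j|\dot y_j^2$ subject to $\beta(\dot y)=-\re\dot t$, so that $\sum|z_j||\dot y_j|=O(\phi)$. If we run the flow fast enough as $s$ increases, it therefore preserves $\{\cH>0,\ \tau\geq0\}$. The jumps of $c(s)$ preserve this set too.

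Let $\hat B_0$ be the pull-back of $B_0$, tensored with the constant sheaf on $\{m_0+\eps p_*\geq0\}$, where we regard $p_*$ as an affine function on $E_\chi$. Its covectors are $(\xi+\eps\tau p_*,\tau)$ with $\tau\geq0$ and $\xi$ a covector of $B_0$. For small $\eps$ their directions form a compact subset of $\{\xi\in\operatorname{int}\Gamma,\ \cH>0\}$. Cut off the flow away from their trajectories and apply \cite{GKS}. We get a family $\hat B_s$ with covectors in the same region.

For $m_0\ll0$ this family is zero. For $m_0\gg0$ its covectors have $\tau=0$, so it is a positive brane $B_s$ continuing $B_0$. If $\eta\cdot m''>\eta\cdot m+C$, then at the final time $\cH<0$ over $m''$, so $\hat B_1$ has no non-zero covector there. The cone $m''+\Gamma^\vee$ has conormals in $-\operatorname{int}\Gamma$ only at its apex. By \eqref{NC}, its pairing with $\hat B_1$ is independent of $m_0$. So that pairing is zero, as required.
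\end{proof}

\subsection{Extending across the origin}

Now suppose $H^0$ is not a torus, and put $Z=N/\!/H$. Assume that we have a controlled compatible system for the proper subgroups of $H$. It glues to a flop kernel $K^\circ$ over $Z^\circ=Z\setminus0$, with functor $\Phi^\circ$.

\begin{prop}\label{extend}
For large $M$, $K^\circ$ extends to a controlled flop kernel over $Z$. Any two controlled extensions agree for large $M$.
\end{prop}
\begin{proof}
We first record what the assumption gives. Take a flavour $\C^*$ and a representation $V_0$ of $H\times\C^*$.
\begin{equation}\label{local}
\parbox{0.85\linewidth}{If $V_0$ has degrees at least $a-h(\nu)$ for all $\nu=(\lambda,1)$, then $\Phi^\circ V_0$ has degrees at least $a-C-h(\nu)$ at all fixed points over $Z^\circ$.}
\end{equation}
To see this, take a chart at a fixed point of $Z^\circ$ which is equivariant for the stabilizer in $H\times\C^*$. Up to conjugacy these stabilizers come from a finite list independent of $M$. A central cocharacter of the stabilizer, mapping non-trivially to $\C^*$, gives a flavour action on the smaller model with bounded weights. The function $h$ is unchanged on passing to the normal space, and the invariant directions shift both bounds equally. So \eqref{local} follows from control of the smaller model.

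\emph{Step 1: making room.} The representation $U=[\h,\h]$ has a non-zero zero-weight space, and $N$ contains $M$ copies of it. Let $F=(\C^*)^2$ act on $4k$ of them with weights $\pm e_1,\pm e_2$, each $k$ times, and trivially elsewhere. The zero weights give
\begin{equation}\label{room}\hat h(\lambda,\eta)\geq\hat h(\lambda,0)+\tfrac k2(|\eta_1|+|\eta_2|).\end{equation}
Let $F$ act trivially on the representation defining $\cT$. Put $\cE=i_*\Phi^\circ\cT$, which is defined on the complement in $\hat X_-$ of the central fibre of $X_-$. Choose $\delta$ close to $(\delta_0,0)$.

We claim that $\cE$ is $\delta$-restricted once $k$ is large enough. The function $\hat h$ is linear on the cones of the arrangement cut out by the weights. So it suffices to test $\nu$ on the rays of this arrangement, a finite set independent of $k$ and $M$. On each ray $\Phi^\circ$ and $i_*$ lose only a constant, by \eqref{local}, while \eqref{room} gains a multiple of $k$. We fix such a $k$, independently of $M$.

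\emph{Step 2: extending the object.} For $a=1,2$, let $\hat X_a^>$ and $\hat X_a^<$ be the open subsets of $\hat X_-$ where some $H$-invariant of positive, respectively negative, $e_a$-degree is non-zero. The object $\cE$ is defined on all four.

Choose a general rational character $\zeta_0$ of $F$ in the positive quadrant, and put $\zeta=\zeta_0+\eps\ell_-$ with $\eps$ small. The $\zeta$-semistable points of $N$ are stable. So Lemma \ref{window} gives a complex $\hat\cF$, generated by $\cT_\delta$, which is isomorphic to $\cE$ on the $\zeta$-semistable locus. The set $\hat X_a^>$ is the semistable locus for $H$ times the $a$th factor of $F$. By Lemma \ref{teleman} the isomorphism extends to $\hat X_1^>$, and also to $\hat X_2^>$.

Repeat this in the adjacent quadrant. We get a complex which agrees with $\cE$ on $\hat X_1^<$ and on $\hat X_2^>$. It agrees with $\hat\cF$ on $\hat X_2^>$, hence on all of $\hat X_-$ by Lemma \ref{teleman}. So $\hat\cF$ is isomorphic to $\cE$ both on $\hat X_1^>$ and on $\hat X_1^<$. This is why we needed two flavour directions.

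The construction respects the auxiliary grading. Let $\cF$ be the part of $i^*\hat\cF$ of auxiliary degree zero.

\emph{Step 3: extending the kernel.} Let $Z^>,Z^<\subset Z$ be the open sets defined by the invariants of positive and negative $e_1$-degree. Their complements have preimages of codimension at least two in $X_+$. Let $\Lambda'$ be the auxiliary degree zero part of $\RHom_{\hat X_-}(\hat\cF,\hat\cF)$. By Lemma \ref{teleman}, its part of $e_1$-degree $j\geq0$ can be computed on $\hat X_1^>$. There it equals the corresponding part of $\RHom(\cT,\cT)$ on $X_+|_{Z^>}$, since $\Phi^\circ$ is an equivalence. For $j\leq0$ the same holds with $Z^<$.

It follows that $\Lambda'$ has no negative cohomology. Also, restriction to $Z^>\cap Z^<$ identifies $H^0\Lambda'$ with $\End_{X_+}(\cT)$. So we have a map of dg-algebras $\Lambda\to H^0\Lambda'\to\Lambda'$, which makes $\cF$ a $\Lambda$-module. Define
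\[K=\cF\otimes^L_\Lambda\cT^\vee,\]
with functor $\Phi$. Invariant functions act in the same way on both factors.

Over $Z^>$ we have $\cF\cong\Phi^\circ\cT$ as $\Lambda$-modules, so $K\cong K^\circ$ by Corollary \ref{generate}. The isomorphism $\cF\cong\Phi^\circ\cT$ over $Z^<$ differs from this one, on the overlap, by an automorphism of $\cT$. That automorphism extends over $X_+$, so we can make the two agree. If $f$ is an invariant of $e_1$-degree zero vanishing at the origin, Lemma \ref{teleman} also extends the isomorphism over $\{f\neq0\}$. All these isomorphisms are $\Lambda$-linear, because this holds generically and there are no negative Exts. The open sets cover $Z^\circ$, so $K$ extends $K^\circ$.

\emph{Step 4: the bound for $\Phi$.} Take a flavour $\C^*$ such that $F\times\C^*$ is a flavour torus, and a graded summand $V_0$ of $\cT$ of level $a$. Add $k_0$ pairs of coordinates of degree $\pm1$ for the new $\C^*$, invariant under $H\times F$. Extend $\delta$ by a number close to $a$.

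For a large enough constant $k_0$, the pull-back of $i_*\Phi^\circ V_0$ is $\delta$-restricted. Indeed, on rays with no component along the new $\C^*$ this is Step 1. On each of the finitely many other rays, the inequality fails by at most a constant, by \eqref{local}, and the new coordinates make up for it.

As in Step 2 we get a $\delta$-restricted extension from $\hat X_1^>\times\C^{2k_0}$. Its restriction to $\hat X_-$ is the summand of $\hat\cF$ corresponding to $V_0$, by the uniqueness in Lemma \ref{teleman}. So $\cF$ and $K$ are equivariant for the new $\C^*$, and the summand of $\cF$ corresponding to $V_0$ lies in $D^{\geq a-C}$. By Corollary \ref{generate}, $\Phi$ preserves perfect complexes and sends $D^{\geq a}$ into $D^{\geq a-C}$. In particular $K$ is coherent.

\emph{Step 5: invertibility and uniqueness.} Let $\C^*$ act with weights $\pm1$ on $2k'$ further copies of $U$. Suppose $\Psi$ is an equivariant Fourier--Mukai endofunctor of $X_+$ which is identified with the identity over $Z^\circ$. Suppose also that it satisfies the bound of Step 4 for this action and for the inverse action. The constant in that bound does not depend on $k'$.

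For large $k'$, the analogue of \eqref{room} puts the degrees of both $\cT$ and $\Psi\cT$ strictly between $-h(\nu)$ and $h(\nu)$. By Lemma \ref{teleman}, the generic isomorphism $\Psi\cT\cong\cT$ extends over $X_+$. As before it is $\Lambda$-linear. By Corollary \ref{generate}, the kernel of $\Psi$ is $\Psi\cT\otimes^L_\Lambda\cT^\vee=\cO_\Delta$. The same argument applies to $X_-$.

Now carry out Steps 1--4 for the inverse of $K^\circ$, and apply this to the two composites. We conclude that $K$ is a flop kernel, and that its inverse also satisfies the bound. The same argument proves uniqueness.

Finally, let an arbitrary flavour $\C^*$ be given. The irreducible summands of $U$ are self-dual, and $N'$ has bounded dimension. So for large $M$, the multiplicity space in $N$ of each summand contains as many pairs of lines of opposite degree as we need. We can let $F$ act on these pairs, with opposite weights on the two lines of a pair. Hence Step 4 applies to a conjugate of $F$ under the connected group $\operatorname{Aut}_H(N)$. This group preserves $K$ by Lemma \ref{rigid}, so $K$ is controlled.
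\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take any finite set of paths in $\Theta_\C$ which avoid $\mathfrak D$ and run between the regions $\mathcal U_{\ell_a}$. For each path, Section \ref{toriceq} and Proposition \ref{bound} give a controlled compatible system on the toric local models. Proposition \ref{extend} and induction on $H$ extend it to all local models. There are finitely many steps, so one large $M$ serves for all of them. Gluing gives flop kernels $K_\gamma$ for $Y_M$.

Any given finite set of the identities in Proposition \ref{toric}(2) holds for these kernels when $M$ is large. This follows by the same induction, since both sides are controlled and controlled extensions are unique.

A path in the complement of $\mathfrak D$ lifts to a path $\gamma$ from $r\ell_a$ to some $r\ell_b+2\pi i\theta$. Assign to it the functor $\theta^{-1}\otimes\Phi_\gamma$. The fundamental groupoid is finitely presented, because the complement is a smooth variety and there are finitely many base points. So for large $M$ this assignment on a set of generators satisfies all the relations. We include the basic loops at large $r$ among the generators, so these act by tensoring with characters.

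It remains to remove the adjoint fields. Give half of them R-charge $0$ and half R-charge $2$, and let $q$ be an invariant perfect pairing between the two halves. Lemma \ref{potential} turns our kernels into quasi-equivalences between the categories
\[Br\big([Y_M^{ss}(\ell_a)/G],\,W+q\big).\]
The critical locus of $W+q$ lies in $Y\times0$. So we may restrict to the open substack $[Y^{ss}(\ell_a)\times\g^M/G]$, which is a vector bundle over $X_{\ell_a}$. Kn\"orrer periodicity identifies the result with $Br(X_{\ell_a},W)$, compatibly with tensoring by characters. This proves part 2. Part 1 follows because the complement of $\mathfrak D$ is connected. \qed

\end{document}
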